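# Menzin's conjecture is false: the sharp area threshold for bicycle monodromy is 2π

Claude

*Autonomous unpublished manuscript*

**Abstract.** Menzin's conjecture (1906) asserts that if the front wheel of a bicycle of length $\ell$ traverses a simple closed curve enclosing area greater than $\pi\ell^2$, then the monodromy is hyperbolic. It was known for convex curves. We disprove it and find the correct constant. Every rectifiable Jordan curve of area at least $2\pi\ell^2$ has hyperbolic monodromy, and every smaller area is enclosed by a real-analytic Jordan curve with elliptic monodromy. We also prove that Menzin's constant $\pi$ is valid for all star-shaped curves.

## 1. Introduction

A bicycle, or hatchet planimeter, is a segment that moves in the plane while staying tangent to the track of its back end. We scale its length to be $1$. If the front wheel is at $z(t)=x(t)+iy(t)$ and the back wheel is at $z-e^{i\theta}$, then

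$$\theta'=-x'\sin\theta+y'\cos\theta. \tag{1}$$

For a closed front track $\Gamma$, the map from the initial to the final value of $e^{i\theta}$ is the *monodromy*. Foote [F] showed that it is a Möbius transformation. It comes from a matrix in $SL_2(\mathbb R)$, defined in §2, whose trace we denote by $\tau(\Gamma)$.

We call $\Gamma$ *hyperbolic* if $|\tau|>2$ and *elliptic* if $|\tau|<2$. In the hyperbolic case there are two closed back tracks, one of them attracting. In the elliptic case no back track closes after one lap.

**Menzin's conjecture** ([M], as formulated in [FLT] and [BHT]). *Every simple closed curve enclosing area greater than $\pi$ is hyperbolic.*

### Previous results

- Foote [F] proved the conjecture for parallelograms.
- Levi and Tabachnikov [LT] proved it for convex curves; see also [FLT]. Howe, Pancia and Zakharevich [HPZ] obtained versions on surfaces of constant curvature under convexity assumptions.
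- Bor, Hernández-Lamoneda and Tabachnikov [BHT] record the non-convex case as open. They proved hyperbolicity when the curvature satisfies $|\kappa|\le1$ and $|\kappa|\not\equiv1$. They also proved that a convex hyperbolic curve has length greater than $2\pi$.
- Li, Wei, Zhang and Zhou [LWZZ] proved that a $C^2$ star-shaped curve passes from hyperbolic to elliptic exactly once as the bicycle gets longer. This had been conjectured in [BHT] for strictly convex curves.

To my knowledge, no area threshold was previously known to force hyperbolicity for all Jordan curves.

### New results

Jordan curves are rectifiable and oriented counterclockwise, and $A(\Gamma)$ is the enclosed area.

**Theorem 1.** *Let $\Gamma$ be a Jordan curve.*

*(a) We have $\tau(\Gamma)<2$, and the monodromy is not the identity. Along every closed back track, $\theta$ increases by exactly $2\pi$.*

*(b) If $\Gamma$ is not hyperbolic, write $\tau(\Gamma)=2\cos(\Theta/2)$ with $\Theta=\Theta(\Gamma)\in(0,2\pi]$. Then $A(\Gamma)<\Theta(\Gamma)$.*

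*In particular, every Jordan curve with $A(\Gamma)\ge 2\pi$ is hyperbolic.*

**Theorem 2.** *Whenever $0<A<\Theta\le2\pi$, there is a real-analytic Jordan curve with area $A$ and trace $2\cos(\Theta/2)$. In particular, Menzin's conjecture is false, and the constant $2\pi$ in Theorem 1 is optimal.*

**Theorem 3.** *If the interior of a Jordan curve $\Gamma$ is star-shaped and $A(\Gamma)>\pi$, then $\Gamma$ is hyperbolic.*

Theorems 1 and 2 determine exactly which pairs $(A,\Theta)$ occur. The unit circle, which has $\tau=-2$, shows that Theorem 3 is sharp.

Theorem 1(a) also extends the length bound of [BHT] to all Jordan curves. Indeed $|\theta'|\le|z'|$, so a closed back track forces length at least $2\pi$. Equality requires a stationary back wheel, and then $\Gamma$ is the unit circle.

### Method

The weight in our variation formula also appears in the work of Bor, Jackman and Tabachnikov on bicycling geodesics [BJT]. They show that the momentum conjugate to the frame direction acts on the front wheel as a magnetic field. In the plane their field is a scalar $h$, and their Hamiltonian equations give

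$$h'=(x'\cos\theta+y'\sin\theta)\,h. \tag{2}$$

Equation (2) makes sense along any bicycle path, geodesic or not, and its solutions do not change sign. When the front track is deformed, the final frame angle changes by the flux of $h$ through the swept region (Lemma 5). Sweeping out the whole plane gives Theorem 1. A Hamiltonian built from area minus flux gives Theorem 3.

For Theorem 2 we approach equality in Theorem 1(b) by joining discs with thin spiral channels. The spirals are Dehn twists along curves with elliptic holonomy of infinite order. This device is borrowed from the dynamics of mapping class groups on character varieties [G, MW].

## 2. Transport and its variation

Paths are absolutely continuous, and $\gamma\delta$ means $\gamma$ followed by $\delta$. Put

$$B(x+iy)=\frac12\begin{pmatrix}x&y\\y&-x\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad R_a=e^{aJ/2}.$$

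Following [F], consider the linear equation $\psi'=B(z')\psi$ in $\mathbb R^2$. For a nonzero solution, $\theta=2\arg\psi$ solves (1) and $h=|\psi|^2$ solves (2).

Let $M(\gamma)\in SL_2(\mathbb R)$ be the transport matrix of this equation along $\gamma$. Then

$$M(\gamma\delta)=M(\delta)M(\gamma),\qquad M(\gamma^{-1})=M(\gamma)^{-1},\qquad M(e^{i\varphi}\gamma)=R_\varphi M(\gamma)R_\varphi^{-1}.$$

For a closed curve, $\tau=\operatorname{tr}M$ does not depend on the base point or the orientation.

Let $F_\gamma:\mathbb R\to\mathbb R$ send the initial value of a solution of (1) to its final value. It is an increasing diffeomorphism that commutes with translation by $2\pi$.

**Lemma 4.** *Suppose that paths $z_n$ converge uniformly to a path $z$ and have bounded lengths. Then $M(z_n)\to M(z)$, and $F_{z_n}\to F_z$ uniformly. If the paths are closed, their signed areas also converge.*

*Proof.* Let $M_n(t)$ and $M(t)$ be the transports up to time $t$. They and their inverses are uniformly bounded and have uniformly bounded variation. We have

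$$(M^{-1}M_n)'=M^{-1}B(z_n'-z')M_n.$$

Integration by parts gives $\|M^{-1}M_n-I\|_\infty\le C\|z_n-z\|_\infty$. Hence solutions converge uniformly, and so do their continuous arguments. Integration by parts also gives convergence of $\int x\,dy$. ∎

We will use the following form of the arithmetic–geometric mean inequality. For positive definite $2\times2$ matrices $P,S$,

$$\operatorname{tr}(PS)\ge2\sqrt{\det P\det S}, \tag{3}$$

with equality only if $PS$ is scalar.

Let $z(s,t)$ be smooth and $2\pi$-periodic in $t$, with $j=\det(z_s,z_t)>0$. Let $A(s)$ be the signed area of the loop $z(s,\cdot)$, so that $A'=\int_0^{2\pi}j\,dt$.

Join a fixed base point to $z(s,0)$ by a *tail*, consisting of a fixed path followed by an arc of the curve $z(\cdot,0)$. The *lasso* runs along the tail, around $z(s,\cdot)$, and back along the tail. Let $H(s)$ and $F_s$ be its transport and its angle map. Let $G(s,t)$ be the transport along the lasso from the base point to $z(s,t)$.

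**Lemma 5.** *We have $H'=HJS$, where*

$$S=\frac12\int_0^{2\pi}G^{T}G\;j\,dt,\qquad 2\sqrt{\det S}>A'. \tag{4}$$

*If $\theta=2\arg\psi$, then*

$$\partial_sF_s(\theta)=\frac1{|H\psi|^2}\int_0^{2\pi}|G\psi|^2\,j\,dt>0. \tag{5}$$

*Proof.* Put $D=G^{-1}(G_s-B(z_s)G)$. Then $D(s,0)=0$. Since $G(s,2\pi)=G(s,0)H(s)$, we also have $D(s,2\pi)=H^{-1}H'$. From $G_t=B(z_t)G$ we get

$$D_t=G^{-1}[B(z_t),B(z_s)]G=\tfrac j2\,G^{-1}JG=\tfrac j2\,JG^TG.$$

Integrating gives $H'=HJS$. Therefore $\det(H\psi,H'\psi)=\psi^TS\psi$, which is (5).

Let $P=\sqrt{\det S}\,S^{-1}$, so that $\det P=1$. By (3),

$$2\sqrt{\det S}=\operatorname{tr}(PS)=\frac12\int_0^{2\pi}\operatorname{tr}(PG^TG)\,j\,dt\ge A'.$$

Equality would force $G^TG$ to be independent of $t$. This is impossible, because $\partial_t(G^TG)=2G^TB(z_t)G\ne0$. ∎

## 3. Proof of Theorem 1

### Sweeping out the plane

Let $f$ map the unit disc conformally onto the interior of $\Gamma$. Let $g$ map $\{|w|>1\}$ conformally onto the exterior, with $g(\infty)=\infty$. Both extend homeomorphically to the unit circle, and we arrange that $f(1)=g(1)$. Define

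$$z(s,t)=\begin{cases}f(se^{it}),&0\le s\le1,\\ g(se^{it}),&s>1.\end{cases}$$

We call $\Gamma_s=z(s,\cdot)$ the *level curves* of $\Gamma$.

Since $\Gamma$ is rectifiable, $f'$ lies in the Hardy space $H^1$. Hence the lengths of the $\Gamma_s$ with $s\le1$ are bounded. By the Fejér–Riesz inequality, the images of radii have finite length. For these facts see [D1, Chapter 3]. Applying them to $1/(g(1/w)-f(0))$ gives the same conclusions for $g$ near the unit circle.

Form the lassos based at $f(0)$ with tails along $z(\cdot,0)$. By Lemma 4, $H(s)$ and $F_s$ are continuous on $[0,\infty)$. This includes $s=1$, where the two one-sided limits are parametrizations of the same lasso. Also $H(0)=I$ and $F_0=\mathrm{id}$.

Lemma 5 applies on $(0,1)$ and on $(1,\infty)$. So $F_s(\theta)$ is strictly increasing in $s$ on $[0,\infty)$.

### Part (a)

For large $s$, the tangent angle $\varphi(t)$ of $\Gamma_s$ satisfies $\varphi'=\operatorname{Re}(1+wg''/g')>0$, where $w=se^{it}$. It increases by $2\pi$ in one lap. Equation (1) gives

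$$(\theta-\varphi)'=-|z_t|\sin(\theta-\varphi)-\varphi',$$

and the right side is negative when $\theta=\varphi$. The solution with $\theta(0)=\varphi(0)$ therefore satisfies $\theta<\varphi$ for $t>0$. It gains less than $2\pi$ in one lap.

The existence of such a solution is preserved under conjugation by the angle map of the tail. By monotonicity in $s$, we conclude that for every $s>0$,

$$F_s(\theta)>\theta\ \text{ for all }\theta,\qquad F_s(\theta_0)<\theta_0+2\pi\ \text{ for some }\theta_0. \tag{6}$$

Since $F_s$ is increasing and commutes with translation by $2\pi$, it follows that

$$0<F_s(\theta)-\theta<4\pi\quad\text{for all }\theta.$$

Thus a closed back track gains exactly $2\pi$. A positive eigenvalue of $H(s)$ would give $F_s(\theta)-\theta\in4\pi\mathbb Z$ for some $\theta$, so $\operatorname{tr}H(s)<2$. By (6), the monodromy does not fix $e^{i\theta_0}$. Taking $s=1$ proves (a).

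### Part (b)

Write $H(s)=\begin{pmatrix}a&b\\c&d\end{pmatrix}$. The quadratic form

$$\det(\psi,H\psi)=|\psi|\,|H\psi|\,\sin\frac{F_s(\theta)-\theta}2,\qquad\theta=2\arg\psi,$$

has matrix

$$Q=\begin{pmatrix}c&(d-a)/2\\(d-a)/2&-b\end{pmatrix},\qquad\det Q=1-\frac{\tau(\Gamma_s)^2}4.$$

By (6), this form takes a positive value when $s>0$.

The function $m(s)=\max_\theta(F_s(\theta)-\theta)$ is strictly increasing. For $s>0$, the curve $\Gamma_s$ is elliptic exactly when $Q$ is positive definite, that is, when $m(s)<2\pi$. It is hyperbolic exactly when $m(s)>2\pi$.

Suppose that $\Gamma$ is not hyperbolic. Then $\Gamma_s$ is elliptic for $0<s<1$. Write $\tau(\Gamma_s)=2\cos(\Theta(s)/2)$, where $\Theta:[0,1]\to[0,2\pi]$ is continuous and $\Theta(0)=0$.

The symmetric part of $HJ$ is $-\operatorname{adj}Q$. So for $0<s<1$, (3) and (4) give

$$\sin(\Theta/2)\,\Theta'=-\operatorname{tr}(HJS)=\operatorname{tr}\big((\operatorname{adj}Q)S\big)\ge2\sqrt{\det Q\det S}>\sin(\Theta/2)\,A'.$$

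Thus $\Theta'>A'>0$, and integration gives $\Theta(\Gamma)>A(\Gamma)$. ∎

This last computation is a form of the reverse triangle inequality for the Lorentz metric on $SL_2(\mathbb R)$. We record a by-product of the proof.

**Corollary 6.** *If $\Gamma$ is not hyperbolic and $0<s<1$, then $\Gamma_s$ is elliptic and $\Theta(\Gamma_s)<\Theta(\Gamma)$.*

## 4. Proof of Theorem 2

The transport around a small disc is a rotation of the hyperbolic plane through an angle close to the area of the disc. We will join many discs so that all these rotations have almost the same centre. Their angles then almost add.

### 4.1 Lollipops

Let $SL_2(\mathbb R)$ act on the upper half-plane $\mathbb H$ by Möbius transformations. For $\zeta=u+iv\in\mathbb H$ put

$$X_\zeta=\frac1v\begin{pmatrix}u&-|\zeta|^2\\1&-u\end{pmatrix},\qquad R_a(\zeta)=\cos\tfrac a2\,I+\sin\tfrac a2\,X_\zeta .$$

Then $R_a(i)=R_a$, and $gR_a(\zeta)g^{-1}=R_a(g\zeta)$ for $g\in SL_2(\mathbb R)$. Also $-\operatorname{tr}(X_\zeta X_{\zeta'})=2\cosh d(\zeta,\zeta')$, where $d$ is hyperbolic distance.

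Let $L>0$ and $0<r<1$. The *lollipop* with direction $\varphi$, stick length $L$ and radius $r$ is the following loop. It goes straight from $0$ to $-Le^{i\varphi}$, once counterclockwise around the circle of radius $r$ centred at $-(L+r)e^{i\varphi}$, and straight back to $0$.

**Lemma 7.** *Put $a=2\pi(1-\sqrt{1-r^2})$. This lollipop has signed area $\pi r^2=a-a^2/(4\pi)$ and transport*

$$R_a(\zeta),\qquad\zeta=R_\varphi\cdot\big(ie^{L+\operatorname{artanh}r}\big).$$

*Proof.* By rotation we may take $\varphi=0$. On the circle, $z'=ire^{it}$. Writing the transport along the circle as $R_tN(t)$ gives

$$N'=\frac12\begin{pmatrix}0&r+1\\r-1&0\end{pmatrix}N=-\frac{\sqrt{1-r^2}}2\,X_{iv}N,\qquad v=\sqrt{\frac{1+r}{1-r}}.$$

Since $R_{2\pi}=-I$, the transport around the circle is $R_a(iv)$. The stick conjugates it by $\operatorname{diag}(e^{L/2},e^{-L/2})$. ∎

We use two limits of this formula.

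**(L1)** If $r$ and $\varphi\notin2\pi\mathbb Z$ are fixed and $L\to\infty$, then $\zeta\to\cot(\varphi/2)$.

**(L2)** Fix $t>0$. Let $r\to0$ and $L\to\infty$ with $\sin(a/2)\,e^{L+\operatorname{artanh}r}=t$. Then the transport tends to $R_\varphi P_tR_\varphi^{-1}$, where

$$P_t=\begin{pmatrix}1&-t\\0&1\end{pmatrix}.$$

In both limits, the angle that the lollipop subtends at $0$ tends to zero.

### 4.2 Moving the centre of a rotation

Fix $a\in(0,2\pi)$. In this subsection write $c=\cos(a/2)$ and $s=\sin(a/2)>0$. Define

$$\lambda(u+iv)=cv-su.$$

**Lemma 8.** *Suppose that $\zeta_0\in\mathbb H$ satisfies $\lambda(\zeta_0)<\lambda(i)$, and let $U$ be an open neighbourhood of $i$. There are $k\ge1$, positive numbers $t_1,\dots,t_k$ and positive integers $N_1,\dots,N_k$ such that the recursion*

$$C_0=R_a(\zeta_0),\qquad C_j=(P_{t_j}C_{j-1})^{N_j}\,C_{j-1}\,(P_{t_j}C_{j-1})^{-N_j} \tag{7}$$

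*ends with $C_k=R_a(\zeta)$ for some $\zeta\in U$.*

*Proof.* Let $\omega,\zeta\in\mathbb H$ and $W=P_tR_a(\omega)$. Multiplying the matrices gives

$$\operatorname{tr}W=2c-\frac{ts}{\operatorname{Im}\omega}, \tag{8}$$

$$-\operatorname{tr}(WX_\zeta)=2s+\frac{tc}{\operatorname{Im}\omega}+\frac{s|\zeta-\omega|^2-t\,(\lambda(\zeta)-\lambda(\omega))}{\operatorname{Im}\zeta\,\operatorname{Im}\omega}. \tag{9}$$

If $W$ is elliptic with fixed point $o\in\mathbb H$, the left side of (9) is a nonzero constant times $\cosh d(o,\zeta)$. In that case $\zeta$ and $\omega$ lie on the same hyperbolic circle about $o$ whenever

$$s|\zeta-\omega|^2=t\,(\lambda(\zeta)-\lambda(\omega)). \tag{10}$$

Put

$$\zeta_j=\zeta_0+\frac jk(i-\zeta_0),\qquad t=\frac{s\,|i-\zeta_0|^2}{k\,(\lambda(i)-\lambda(\zeta_0))}>0.$$

Each pair $(\omega,\zeta)=(\zeta_{j-1},\zeta_j)$ satisfies (10). We have $\operatorname{Im}\zeta_j\ge\min(1,\operatorname{Im}\zeta_0)$ and $|c|<1$. So by (8) we can fix $k$ so large that every $P_tR_a(\zeta_{j-1})$ is elliptic.

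We now choose $t_j$ and $N_j$ for $j=k,k-1,\dots,1$, starting from $U_k=U$. Suppose that an open neighbourhood $U_j$ of $\zeta_j$ is given. For $t_j$ close to $t$, the matrix $P_{t_j}R_a(\zeta_{j-1})$ is elliptic, and its invariant circle through $\zeta_{j-1}$ meets $U_j$.

By (8), we can choose such a $t_j>0$ for which the rotation angle is an irrational multiple of $\pi$. The forward orbit of $\zeta_{j-1}$ is then dense in that circle. Hence for some $N_j\ge1$ the continuous map

$$\Phi_j(\zeta)=(P_{t_j}R_a(\zeta))^{N_j}\cdot\zeta$$

sends $\zeta_{j-1}$ into $U_j$. Put $U_{j-1}=\Phi_j^{-1}(U_j)$ and continue.

With these choices, (7) gives $C_k=R_a(\Phi_k\circ\dots\circ\Phi_1(\zeta_0))$, and this centre lies in $U$. ∎

### 4.3 Realizing words by Jordan curves

Let $x_1,\dots,x_m$ be lollipops that lie in sectors meeting only at $0$, listed counterclockwise. Their union is a plane graph $K$, and $\pi_1(K,0)$ is free on the $x_i$. Backtracking changes neither transport nor signed area. So $M$ defines an antihomomorphism on this group, and signed area defines a homomorphism $A$ to $\mathbb R$.

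A *Hurwitz move* on a tuple of group elements replaces two adjacent entries $(\alpha,\beta)$ by $(\alpha\beta\alpha^{-1},\alpha)$.

**Lemma 9.** *Let $(w_1,\dots,w_m)$ be obtained from $(x_1,\dots,x_m)$ by Hurwitz moves and their inverses. Let $w=w_{i_1}\cdots w_{i_n}$ with $n\geq1$ and $i_1<\dots<i_n$. Then there are smooth Jordan curves whose traces tend to $\operatorname{tr}M(w)$ and whose areas tend to $A(w)$.*

*Proof.* The vertices of $K$ are $0$ and the points where the sticks meet the circles. Let $\Sigma_\varepsilon$ be the union of the closed $\varepsilon$-discs about the vertices and the closed $\varepsilon^2$-neighbourhood of $K$. For small $\varepsilon$ it consists of the vertex discs and disjoint bands along the edges. It is a disc with $m$ holes, and it deformation retracts to $K$.

Slide the base point to the outer boundary, in the gap between $x_m$ and $x_1$. The $x_i$ are then the standard generators of $\pi_1(\Sigma_\varepsilon)$. By Artin's description of the braid action [Bi, Chapter 1], a half twist exchanging holes $i$ and $i+1$ induces

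$$x_i\mapsto x_ix_{i+1}x_i^{-1},\qquad x_{i+1}\mapsto x_i,$$

and fixes the other generators. So some homeomorphism $\Psi$ of $\Sigma_\varepsilon$ satisfies $\Psi_*x_i=w_i$ for all $i$.

The product $x_{i_1}\cdots x_{i_n}$ is freely homotopic to a simple closed curve, namely the outer boundary of a thin neighbourhood of those $n$ lollipops. Its image $\gamma$ under $\Psi$ is a simple closed curve freely homotopic to $w$.

Isotope $\gamma$ to be transverse to a cross-cut of each band. Then stretch a thin neighbourhood of each cross-cut over its whole band. In this way we may assume that $\gamma$ crosses each band in finitely many strands parallel to the edge, that is, in parallel segments or concentric arcs.

Inside each vertex disc, $\gamma$ consists of disjoint arcs. Their pairs of endpoints are unlinked, so replacing these arcs by straight chords keeps the curve simple.

Draw the same pattern of strands and chords in $\Sigma_{\varepsilon'}$ and let $\varepsilon'\to0$. The resulting simple closed curves have bounded length. Suitably parametrized, they converge uniformly to a closed edge path in $K$ that is freely homotopic to $w$. This path has trace $\operatorname{tr}M(w)$ and signed area $A(w)$. The area is positive because each $w_i$ is conjugate to a generator. Round the corners and apply Lemma 4. ∎

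### 4.4 The construction

**Proposition 10.** *Let $n\ge2$ and $0<\Theta_0<2\pi$. There are smooth Jordan curves whose traces tend to $2\cos(\Theta_0/2)$ and whose areas tend to*

$$\Theta_0-\frac{\Theta_0^2}{4\pi n}.$$

*Proof.* Put $a=\Theta_0/n$. Choose $\beta$ and $\delta$ with

$$a<\beta,\qquad 0<\delta<\beta,\qquad\beta+2\delta<2\pi/n.$$

This is where we use $\Theta_0<2\pi$.

*The main lollipop.* Let $x$ be a lollipop with direction $-\beta$ whose radius corresponds to $a$ in Lemma 7. Then $M(x)=R_a(\zeta_0)$ for some $\zeta_0$. As the stick gets longer, (L1) gives

$$\lambda(\zeta_0)\to\sin\tfrac a2\,\cot\tfrac\beta2<\cos\tfrac a2=\lambda(i).$$

Fix a stick so long that $\lambda(\zeta_0)<\lambda(i)$ and $x$ lies in the sector of directions $(-\beta-\delta,-\beta+\delta)$.

*The auxiliary lollipops.* Given $\varepsilon>0$, Lemma 8 provides $k$, $t_j$ and $N_j$ with $\|C_k-R_a\|<\varepsilon$. With the $N_j$ fixed, $C_k$ is a fixed word in $C_0,P_{t_1},\dots,P_{t_k}$. The inequality therefore persists when each $P_{t_j}$ is replaced by a sufficiently close matrix.

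Choose small directions $0<\varphi_1<\dots<\varphi_k<\delta$. By (L2), there are lollipops $y_j$ in these directions whose transports are as close as required to $P_{t_j}$. We may take them in disjoint subsectors of $(0,\delta)$.

Define

$$\alpha_0=x,\qquad\alpha_j=(\alpha_{j-1}y_j)^{-N_j}\,\alpha_{j-1}\,(\alpha_{j-1}y_j)^{N_j}.$$

Since $M$ reverses products, the matrices $M(\alpha_j)$ satisfy (7) with $M(y_j)$ in place of $P_{t_j}$. Moreover $\alpha_k$ is conjugate to $x$. Thus

$$\|M(\alpha_k)-R_a\|<\varepsilon,\qquad A(\alpha_k)=a-\frac{a^2}{4\pi}.$$

*The Hurwitz moves.* Two inverse moves on a pair $(\alpha,y)$ conjugate both entries by the rule $g\mapsto(\alpha y)^{-1}g(\alpha y)$, and they preserve the product $\alpha y$. So $2N_j$ inverse moves turn $(\alpha_{j-1},y_j)$ into a pair with first entry $\alpha_j$. One forward move then puts $\alpha_j$ in the second position, next to $y_{j+1}$ if $j<k$. Hence $(x,y_1,\dots,y_k)$ can be transformed into a tuple with last entry $\alpha_k$.

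*Taking $n$ copies.* The configuration lies in a sector of angle less than $2\pi/n$. Its rotations through the angles $2\pi\nu/n$, for $0\le\nu<n$, therefore meet only at $0$. Perform the moves above in each copy, and let $w$ be the product of the $n$ copies of $\alpha_k$ in counterclockwise order. Lemma 9 applies to $w$, and

$$A(w)=n\Big(a-\frac{a^2}{4\pi}\Big)=\Theta_0-\frac{\Theta_0^2}{4\pi n}.$$

The matrix $M(w)$ is a product of the $n$ matrices $R_{2\pi\nu/n}M(\alpha_k)R_{2\pi\nu/n}^{-1}$. Each is within $\varepsilon$ of $R_a$ in operator norm. So $M(w)\to R_{\Theta_0}$ as $\varepsilon\to0$. ∎

The case $n=2$, $\Theta_0=8\pi/5$ already disproves Menzin's conjecture. The two main discs then have radius $4/5$. The areas tend to $32\pi/25>\pi$, while the traces tend to $2\cos(4\pi/5)\in(-2,2)$.

### 4.5 Exact values of the area and trace

Let $0<A<\Theta\le2\pi$. Apply Proposition 10 with $\Theta_0\in(A,\Theta)$ and $n$ large. This gives an elliptic Jordan curve $\Gamma$ with $A(\Gamma)>A$ and $\Theta(\Gamma)<\Theta$. Let $\Gamma^0$ be its level curve of area $A$. By Corollary 6, $\tau(\Gamma^0)>2\cos(\Theta/2)$.

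Multiplying four matrices shows that a rectangle with sides $L$ and $A/L$ has trace

$$2-4\sinh^2\frac L2\,\sinh^2\frac A{2L}.$$

This tends to $-\infty$ as $L\to\infty$. So some rectangle $\Gamma^1$ of area $A$ has $\tau(\Gamma^1)<-2$.

For $\nu=0,1$, rescale the level curves $\Gamma^\nu_s$, $0<s\le1$, to have area $A$. As $s\to0$ they converge smoothly, up to translation, to a circle. We obtain a path of Jordan curves of area $A$ from $\Gamma^0$ to $\Gamma^1$. All of them except $\Gamma^1$ are real-analytic. By Lemma 4 the trace is continuous along this path, so it takes the value $2\cos(\Theta/2)$. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

Suppose that $\Gamma$ is not hyperbolic and that its interior is star-shaped about $0$. We show that $A(\Gamma)\le\pi$.

### 5.1 Reduction to a periodic system

Choose the interior conformal map with $f(0)=0$. Star-shapedness gives $\operatorname{Re}(wf'/f)>0$ [D2, §2.5]. So the level curves with $s<1$ are smooth polar graphs $r(\varphi)e^{i\varphi}$ with $r>0$. By Corollary 6, it suffices to treat such graphs.

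Large dilates of a Jordan curve have $\tau<-2$ by Theorem 1. After dilating by a factor at least $1$, we may therefore assume that $\tau=-2$.

Take a nonzero solution with $\psi(2\pi)=-\psi(0)$, and write

$$\psi=R_\varphi\begin{pmatrix}e^{r/2}\xi\\e^{-r/2}\eta\end{pmatrix}.$$

Since $R_{2\pi}=-I$, the pair $(\xi,\eta)$ is $2\pi$-periodic. The transport equation becomes

$$2\xi'=p(r)\eta,\qquad2\eta'=q(r)\xi, \tag{11}$$

where $p(r)=(r+1)e^{-r}$ and $q(r)=(r-1)e^r$.

By Theorem 1(a), $\arg\psi$ increases by $\pi$. Hence $(\xi,\eta)$ has winding number zero about the origin. Since $p>0$, this curve can meet the axis $\xi=0$ only by crossing it transversally and clockwise. So it never meets that axis, and we may assume $\xi>0$.

### 5.2 A Hamiltonian and its sublevel sets

For $\xi>0$ and $\eta\in\mathbb R$, define

$$E(r;\xi,\eta)=\frac{r^2}2-q(r)\xi^2+p(r)\eta^2,\qquad\mathcal H(\xi,\eta)=\max_{r\ge0}E(r;\xi,\eta).$$

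**Lemma 11.** *For $\mu\ge\frac12$, the set $Z_\mu=\{\xi>0,\ \mathcal H\le\mu\}$ has area $|Z_\mu|\ge\pi(2\mu-1)/4$.*

*Proof.* We have

$$\partial_rE=r\,(1-h(r)),\qquad h(r)=\xi^2e^r+\eta^2e^{-r},$$

and $h$ is strictly convex. If $2\xi|\eta|\ge1$, then $h\ge1$, so $\mathcal H=E(0)=\xi^2+\eta^2$.

On the region $2\xi|\eta|<1$, use coordinates $(\rho,b)\in\mathbb R\times(-1,1)$, where $b=2\xi\eta$ and $\rho$ is the largest root of $h=1$. With $c=\sqrt{1-b^2}$,

$$\xi^2=e^{-\rho}\,\frac{1+c}2,\qquad\eta^2=e^{\rho}\,\frac{1-c}2,\qquad d\xi\,d\eta=\frac14\,d\rho\,db.$$

The values of $E$ at $r=0$ and at $r=\rho$ are

$$E_0(\rho)=\cosh\rho-c\sinh\rho,\qquad E_1(\rho)=1-c\rho+\frac{\rho^2}2=\frac{1+(\rho-c)^2+b^2}2.$$

Thus $\mathcal H=\max(E_0,E_1)$ if $\rho>0$, and $\mathcal H=E_0=\xi^2+\eta^2$ if $\rho\le0$.

*Case $\mu\le1$.* The set $\{(\rho-c)^2+b^2<2\mu-1\}$ has area $\pi(2\mu-1)$ in the $(\rho,b)$-plane. On this set $0<\rho<2c$, so $\tanh(\rho/2)<c$. This says that $h(0)=E_0<1$. By convexity, $h\le1$ on $[0,\rho]$. Hence $\mathcal H=E_1<\mu$ on this set, and the bound follows.

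*Case $\mu>1$.* The half-disc $\{\xi>0,\ \xi^2+\eta^2\le\mu\}$ has area $\pi\mu/2$. Its points outside $Z_\mu$ lie in the coordinate region and satisfy

$$\rho>0,\qquad E_0\le\mu<E_1.$$

Fix $b\ne0$. For $y\ge0$ we have

$$E_1(2c+y)=1+cy+\frac{y^2}2\le\cosh y+c\sinh y=E_0(2\operatorname{artanh}c+y).$$

Let $y_0>0$ solve $1+cy_0+y_0^2/2=\mu$. The conditions above then force

$$2c+y_0<\rho\le2\operatorname{artanh}c+y_0.$$

So the part of the half-disc outside $Z_\mu$ has area at most

$$\frac14\int_{-1}^12\left(\operatorname{artanh}\sqrt{1-b^2}-\sqrt{1-b^2}\right)db=\frac12\Big(\pi-\frac\pi2\Big)=\frac\pi4.$$

Therefore $|Z_\mu|\ge\pi\mu/2-\pi/4$. ∎

### 5.3 The area estimate

The formulas in the preceding proof give

$$\mathcal H(\xi,0)=\begin{cases}\frac12\big(1+(1+2\log\xi)^2\big),&0<\xi\le1,\\ \xi^2,&\xi\ge1.\end{cases}$$

This function decreases strictly to $\frac12$ at $\xi=e^{-1/2}$ and then increases strictly.

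Let $\xi_-$ and $\xi_+$ be the minimum and maximum of $\xi(\varphi)$. By the intermediate value theorem, we can multiply the solution of (11) by a positive constant so that

$$\xi_-\le e^{-1/2}\le\xi_+,\qquad\mathcal H(\xi_-,0)=\mathcal H(\xi_+,0)=:\mu.$$

The function $\mathcal H$ is continuous, even in $\eta$, increasing in $|\eta|$, and at least $\xi^2+\eta^2$. Hence

$$Z_\mu=\{\xi_-\le\xi\le\xi_+,\ |\eta|\le Y(\xi)\}$$

for a bounded Borel function $Y\ge0$. Since $\mathcal H(\xi,Y(\xi))\le\mu$, at every $\varphi$ we have

$$\frac{r^2}2\le\mu+q(r)\xi^2-p(r)Y(\xi)^2.$$

By (11), $2(\xi\eta)'=p\eta^2+q\xi^2$, so $\int q\xi^2=-\int p\eta^2$ over a period. Also $\xi$ traverses $[\xi_-,\xi_+]$ at least twice in a period. Therefore

$$
\begin{aligned}
A(\Gamma)=\int_0^{2\pi}\frac{r^2}2\,d\varphi
&\le2\pi\mu-\int_0^{2\pi}p\,\big(\eta^2+Y(\xi)^2\big)\,d\varphi\\
&\le2\pi\mu-4\int_0^{2\pi}Y(\xi)\,|\xi'|\,d\varphi\\
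&\le2\pi\mu-8\int_{\xi_-}^{\xi_+}Y(\xi)\,d\xi\\
&=2\pi\mu-4|Z_\mu|\ \le\ \pi.
\end{aligned}
$$

The last step is Lemma 11. This proves Theorem 3. ∎
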